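# Exponential equidistribution on the space of k-lattices in d-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the space of homothety classes of rank-$k$ discrete subgroups of $\mathbb R^d$, where $2\le k<d$. We prove that a Zariski dense random walk on $\mathrm{SL}_d(\mathbb R)$ with a finite exponential moment equidistributes in $X$ exponentially fast, from every starting point. No averaging in time and no arithmetic assumption is needed. The same holds for Zariski dense walks on $\mathrm{SO}(2,1)$ started at any 2-lattice in a non-degenerate plane. These results strengthen the equidistribution theorems of Sargent and Shapira. The main step rests on a convexity property of entropy and uses no projection theorem.

## 1. Introduction

### 1.1. A motivating question

The *shape* of a rank-2 discrete subgroup $\Lambda\subset\mathbb R^3$ is its class modulo scalings and isometries. Sargent and Shapira [SS] proved that the shapes along an orbit $\Gamma\Lambda$ are dense when $\Gamma<\mathrm{SL}_3(\mathbb R)$ is compactly generated and Zariski dense. They conjectured a similar statement for $\mathrm{SO}(Q)(\mathbb Z)$, where
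$$Q(v):=2v_1v_3-v_2^2,$$
and Bersudsky and Shah [BS] proved it. How long must a word in $\Gamma$ be to approximate a given shape? Our results give the optimal order of magnitude.

**Theorem 1.1.** *Let $\Gamma$ be finitely generated. Assume either that it is Zariski dense in $\mathrm{SL}_3(\mathbb R)$, or that it is Zariski dense in $\mathrm{SO}(Q)(\mathbb R)$ and $Q$ is non-degenerate on the plane of $\Lambda$. Then, for $0<r<1/2$, every shape in a fixed compact set is within $r$ of the shape of $\gamma\Lambda$ for some $\gamma\in\Gamma$ of word length $O(\log(1/r))$.*

This follows by applying Theorems 1.2 and 1.3 below to a bump function of the shape.

### 1.2. Statements of results

Fix $2\le k<d$ and put $G:=\mathrm{SL}_d(\mathbb R)$. Let $X$ be the space of classes $[\Lambda]$ of rank-$k$ discrete subgroups of $\mathbb R^d$ modulo scaling, and let $\pi:X\to\mathrm{Gr}_k(\mathbb R^d)$ send a class to its span. Give $X$ the quotient $d_X$ of a right-invariant Riemannian metric on $G$, and put $\|f\|_{\rm Lip}:=\|f\|_\infty+\mathrm{Lip}(f)$. When $\Lambda$ has covolume one in its span, set
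$$\mathrm{ht}([\Lambda]):=\max\Big(1,\ \max_{v\in\Lambda\smallsetminus\{0\}}\|v\|^{-1}\Big).$$

Let $\mu$ be a probability measure on $G$ with a *finite exponential moment*, meaning $\int\|g\|^\kappa d\mu<\infty$ for some $\kappa>0$. Let $H$ be the Zariski closure of the group generated by its support. We consider the two cases of [SS], the first now in every dimension:

- **Case I:** $H=\mathrm{SL}_d(\mathbb R)$.
- **Case II:** $(k,d)=(2,3)$ and $H=\mathrm{SO}(Q)(\mathbb R)$.

In either case the Grassmannian carries a unique $\mu$-stationary probability measure $\bar\nu$, the Furstenberg measure. Each fibre $\pi^{-1}(p)$ has a Haar probability measure $m_p$. The *natural lift* is the stationary measure
$$\nu:=\int m_p\,d\bar\nu(p).$$

The main theorem of [SS] concerns Case I with $(k,d)=(2,3)$ and $\mu$ compactly supported. It states that $\nu$ is the only stationary probability measure, and that the Cesàro averages of the walk converge to $\nu$, both in law and almost surely. We prove the following.

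**Theorem 1.2.** *In Case I there are $C,c>0$ such that, for all $x\in X$, $n\ge0$ and bounded Lipschitz $f$,*
$$|\mu^{*n}*\delta_x(f)-\nu(f)|\le C\,\mathrm{ht}(x)\,e^{-cn}\,\|f\|_{\rm Lip}.$$

Uniqueness of the stationary measure follows by dominated convergence.

In Case II, let $\mathcal C$ be the circle of planes on which $Q$ is degenerate. Sargent and Shapira found a lattice in $H$ preserving a continuous section of $\pi$ over $\mathcal C$, so equidistribution can fail above $\mathcal C$. Although every trajectory is attracted to $\pi^{-1}(\mathcal C)$, it fails nowhere else.

**Theorem 1.3.** *In Case II there are $C,c>0$ such that, for all $x\in X$ with $\pi(x)\notin\mathcal C$, all $n\ge0$ and all bounded Lipschitz $f$,*
$$|\mu^{*n}*\delta_x(f)-\nu(f)|\le C\,\frac{\mathrm{ht}(x)}{d(\pi(x),\mathcal C)}\,e^{-cn}\,\|f\|_{\rm Lip}.$$

**Corollary 1.4.** *For $x$ and $f$ as in either theorem, and for $\mu^{\otimes\mathbb N}$-almost every $(g_1,g_2,\dots)$,*
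$$\frac1n\sum_{j=1}^nf(g_j\cdots g_1x)=\nu(f)+O\big(n^{-1/2}\log^2n\big).$$

For starting points outside $\pi^{-1}(\mathcal C)$, this answers parts (4) and (5) of the problem that closes the introduction of [SS], with rates.

### 1.3. Sharpness and earlier work

**Remark 1.5.** The form of these bounds cannot be improved in general. If $\mu$ is finitely supported, then $\mu^{*n}*\delta_x$ has only $e^{O(n)}$ atoms, which rules out a superexponential rate. Such a walk needs time of order $\log\mathrm{ht}(x)$ to leave the cusp. It also needs time of order $\log(1/r)$ to move away from an invariant section at distance $r$.

Nor do polynomial moments of $\log\|g\|$ suffice. Take $x=[\mathbb Ze_1+\dots+\mathbb Ze_k]$ and $a=\mathrm{diag}(e^{-1},1,\dots,1,e)$. Let $\mu$ consist of a finitely supported Zariski dense part and atoms $\mu(\{a^j\})\asymp e^{-\sqrt j}$. A single large first step gives $\mu^{*n}*\delta_x\{\mathrm{ht}\ge e^{n+1}\}\ge e^{-O(\sqrt n)}$, whereas $\nu\{\mathrm{ht}\ge e^n\}=O(e^{-n})$. Since $\log\mathrm{ht}$ is Lipschitz, the conclusion of Theorem 1.2 fails.

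Gorodnik, Li and Sert [GLS] classified the stationary measures in Case II and treated walks starting in $\pi^{-1}(\mathcal C)$. They report unpublished work of Bader, Sargent and Shapira on some walks starting outside it; see also the account in [BS]. We therefore claim no priority for Cesàro convergence in Case II. Norm-ball averages of lattice orbits are studied in [BS, BKL]. We know of no earlier rate in the setting of either theorem.

The closest quantitative results are those of Bénard and He [BH1, BH2] on quotients of simple Lie groups by lattices. They obtain an exponential rate for initial measures of positive dimension, and for individual starting points under arithmetic assumptions. Shao [Sh] treats certain approximate random walks attached to self-similar measures. These results do not cover $X$: it has no $G$-invariant probability measure, and the matrices acting on its fibres are not independent.

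We follow the three-step scheme of [BFLM, BH1]: obtain positive dimension, raise it to almost full dimension, and conclude by mixing. Our first step is a variant of the instability of the diagonal in [SS, §6], which comes from [BQ2]. The base supplies the initial separation of points, so no arithmetic is needed.

Our second step replaces the multislicing and projection theorems of [BH1, BH2] by a convexity argument. Averaging entropy over scales is an idea from [HS]. Gaussian smoothing and conditional variance are used to study dimension in [Ki, KK]. The derivative formulas of §3 are of the kind found in [GSV, PP] and in Eldan's stochastic localization [El].

**Problem 1.6.** We leave two questions open. Does Theorem 1.2 hold on the general homogeneous bundles of [GLS]? What is the analogue of Theorem 1.3 for an irreducible $\mathrm{SL}_2(\mathbb R)$ and $k\ge3$, where intermediate fibre measures occur [BKL]?

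## 2. Generalities

Throughout, $g_1,g_2,\dots$ are independent with law $\mu$, unless stated otherwise, and $\gamma_n:=g_n\cdots g_1$. The letters $c$ and $\kappa$ denote small positive constants that may change from line to line. These and the implied constants may depend on $\mu,k,d$ and on parameters fixed in the statement at hand.

### 2.1. A restatement and the plan of the proof

Let $d(p,p')$ be the sine of the angle between the Plücker vectors of $p$ and $p'$. Put $\Delta(p):=1$ in Case I and $\Delta(p):=d(p,\mathcal C)$ in Case II, and write $\Delta(x):=\Delta(\pi(x))$.

**Theorem 2.1.** *Assume Case I or Case II. Let $\Delta(x)>0$ and $\|f\|_{\rm Lip}\le1$.*

*(a) We have $|\mathbb Ef(\gamma_Nx)-\nu(f)|\ll\mathrm{ht}(x)\Delta(x)^{-1}e^{-cN}$.*

*(b) Almost surely, $\sum_{j\le N}f(\gamma_jx)=N\nu(f)+o(N^{1/2}\log^2N)$.*

The core of the paper is §§3–4, where we pass from positive dimension to almost full dimension in a fibre. In §5 we control the cusp, and in §6 we obtain positive dimension. The pieces are assembled in §7.

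### 2.2. The fibre cocycle

Put
$$S:=\mathrm{SL}_k(\mathbb R),\qquad Y:=S/\mathrm{SL}_k(\mathbb Z),\qquad V:=\mathfrak{sl}_k(\mathbb R),\qquad D:=\dim V.$$
We use Hilbert–Schmidt norms to define the metrics on $X$ and $Y$. On $V$ and $\mathrm{End}(V)$ these norms are written $|\cdot|$, while operator norms are written $\|\cdot\|$. The traceless part of $\Sigma\in\mathrm{End}(V)$ is $\Sigma^\circ$.

A group element $g$ acts on $X$ or $Y$ with Lipschitz constant at most $\|\mathrm{Ad}\,g\|$. Any plane $p$ can be moved to any other plane $p'$ by a rotation that displaces points of $X$ by $O(d(p,p'))$. Let $Y(n)$ be the set of points of $Y$ with injectivity radius at least $e^{-n}$. For large $n$ it contains all points of height at most $e^{cn}$.

A *frame* is a linear isometry $u:\mathbb R^k\to\mathbb R^d$. The map $y\mapsto[uy]$ is a 1-Lipschitz bijection from $Y$ onto the fibre over $u\mathbb R^k$, and it respects Haar measures. The Gram–Schmidt process gives
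$$gu=\lambda\,(g\cdot u)\,b(g,u),$$
where $\lambda>0$, $g\cdot u$ is a frame, and $b(g,u)\in S$ is upper triangular with positive diagonal. The map $b$ is a cocycle, $\|b(g,u)\|\le\|g\|^d$, and
$$g[uy]=[(g\cdot u)\,b(g,u)y].$$
We write $B_n:=b(\gamma_n,u)$. All estimates for $B_n$ will be uniform in $u$.

### 2.3. Lyapunov exponents and growth of vectors

Let $s_1\ge s_2\ge\dots$ denote singular values. Since $H$ is Zariski connected and split, the walk is strongly irreducible and proximal in every irreducible algebraic representation $\rho$ of $H$. We use two standard large deviation estimates [BQ3, Chapters 10, 13, 14].

**(R1)** There are $\lambda_1>\dots>\lambda_d$ such that, for each $\varepsilon>0$,
$$\mathbb P(|\log s_i(\gamma_n)-n\lambda_i|>\varepsilon n)\ll e^{-cn}.$$

**(R2)** Uniformly in unit vectors $v,w$,
$$\mathbb P\big(|\langle\rho(\gamma_n)v,w\rangle|\le e^{-n}\|\rho(\gamma_n)v\|\big)\ll e^{-cn}.$$
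The same holds for products of the transposed matrices.

**Lemma 2.2.** *For such a representation $\rho$, uniformly in $n$ and in unit vectors $v$,*
$$\mathbb E\big(\|\rho(\gamma_n)\|/\|\rho(\gamma_n)v\|\big)^\kappa\ll1.$$

*Proof.* Put $M=\rho(\gamma_n)$. For an orthonormal basis $(e_j)$,
$$\|Mv\|/\|M\|\gg\min_j|\langle v,M^{\mathsf T}e_j\rangle|/\|M^{\mathsf T}e_j\|.$$
For $m\le n$, condition on $g_{m+1},\dots,g_n$ and apply (R2). This gives $\mathbb P(\|M\|/\|Mv\|>e^m)\ll e^{-cm}$. After decreasing $c$, the bound extends to $m\le Cn$ for any fixed $C$. For $m>Cn$ with $C$ large, it follows from $\|M\|/\|Mv\|\le\|M\|\|M^{-1}\|$ and the moment assumption. ∎

**Lemma 2.3.** *The following hold uniformly in frames, unit vectors and planes.*

*(a) For each irreducible representation $\rho$ of $S$, we have $\mathbb E(\|\rho(B_n)\|/\|\rho(B_n)v\|)^\kappa\ll1$.*

*(b) With probability $1-O(e^{-cn})$, we have $s_i(B_n)\ge e^{cn}s_{i+1}(B_n)$ for all $i<k$.*

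*(c) With probability $1-O(e^{-cn})$, we have $d(\gamma_np,\gamma_np')\le e^{-cn}$ and $d(\gamma_np,p')\ge e^{-n}$.*

*Proof.* (a) In Case I, $\rho$ is a Schur module of $\mathbb R^k$. Frames embed it isometrically in the corresponding Schur module of $\mathbb R^d$, which is irreducible under $H$. The ratio in (a) is then bounded by the ratio in Lemma 2.2.

In Case II this argument proves (a) for the standard representation. A vector of $\mathrm{Sym}^j\mathbb R^2$ is a product of $j$ complex linear forms, and norms are multiplicative up to constants. Applying the standard case to real and imaginary parts of the factors proves (a) in general.

(b) The representations $\wedge^i\mathbb R^d$ are irreducible in both cases. By Lemma 2.2, for $i\le k$ the norms $\|\wedge^i(\gamma_nu)\|$ and $\|\wedge^i\gamma_n\|$ agree up to a factor $e^{\varepsilon n}$, with probability $1-O(e^{-cn})$. Now use (R1).

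(c) If $w_p,w_{p'}$ are unit Plücker vectors, then
$$d(gp,gp')\le\frac{s_{k+1}(g)}{s_k(g)}\cdot\frac{\|\wedge^kg\|^2}{\|gw_p\|\|gw_{p'}\|}.$$
So the first bound follows from (R1) and Lemma 2.2. The second is (R2) with $v=w_p$ and $w\perp w_{p'}$. ∎

Since $\|\wedge^iB_n\|\ge1$, parts (a) and (b) imply that for every small fixed $\kappa>0$,
$$\mathbb E\|B_nw\|^{-\kappa}\ll e^{-cn}\qquad(0<i<k,\ w\in\wedge^i\mathbb R^k,\ \|w\|=1).\tag{2.1}$$

### 2.4. A lemma about barycentres

After a bounded change of basis, the logarithm of the cocycle has mean zero and is spread in many directions.

**Lemma 2.4.** *There are $c_1,C_1>0$ with the following property. For all large $L$ and each frame $u$ there is $h=h_L(u)\in S$, measurable in $u$, with $\|h\|\le C_1$. Write $B_Lh=o\,e^a$ with $o$ orthogonal and $a$ symmetric, and put*
$$A:=\mathrm{ad}\,a,\qquad A^\flat:=A\,\mathbf 1_{|A|\le C_1L}.$$
*Then $A$ is symmetric, and:*

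*(a) $\mathbb EA=0$;*

*(b) $\mathbb E\exp(c_1|A-A^\flat|)\le2$;*

*(c) $\mathbb E|[A^\flat,\Sigma]|^2\ge c_1L^2|\Sigma^\circ|^2$ for every $\Sigma\in\mathrm{End}(V)$.*

*Proof.* Put $B=B_L$ and $\mathbf a(b):=(\log s_i(b))_{i\le k}$. Choose $h$ to minimise the continuous proper function $h\mapsto\mathbb E\|\mathbf a(Bh)\|^2$. By convexity of the squared norm and summation by parts,
$$\|\mathbf a(Bh)\|^2-\|\mathbf a(B)\|^2\ge2\sum_{i<k}\log\frac{s_i(B)}{s_{i+1}(B)}\,\log\frac{\|\wedge^i(Bh)\|}{\|\wedge^iB\|}.$$
There are unit vectors $w_i$, depending only on $h$, with $\|\wedge^i(Bh)\|\ge\|\wedge^ih\|\|Bw_i\|$. Also $\|\wedge^ih\|\ge1$ and $\mathbb E\|\mathbf a(B)\|^2\ll L^2$. By Lemma 2.3(a),(b) and Cauchy–Schwarz, the right side has expectation at least $cL\log\|h\|-O(L)$. Hence minimisers are uniformly bounded, and we may select one measurably.

For symmetric traceless $\zeta$, the derivative of $\|\mathbf a(Bhe^{t\zeta})\|^2$ at $t=0$ is $2\,\mathrm{tr}(a\zeta)$. Minimality gives (a).

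Next, $|A|\ll1+\sum_{t\le L}\log\|g_t\|$. Thus $\mathbb Ee^{2c_1|A|}\le e^{O(L)}$ for small $c_1$, and (b) follows for large $C_1$.

For (c), let $S$ act by conjugation on the traceless endomorphisms of $V$. By Schur's lemma this is an orthogonal sum of non-trivial irreducible representations. Let $v$ be the largest component of $\Sigma^\circ$, lying in the summand $\rho$. The top eigenvalue $\lambda$ of the symmetric operator $d\rho(a)$ satisfies $\lambda\gg|A|$. By Lemma 2.3 and the boundedness of $h$, there is a constant $\tau>0$ such that, with probability at least $1/2$,
$$cL\le|A|\le C_1L\qquad\text{and}\qquad|e^{d\rho(a)}v|\ge\tau e^\lambda|v|.$$
On this event, the component of $v$ on eigenvalues at least $\lambda/2$ has norm at least $(\tau-e^{-\lambda/2})|v|$. So $|[A,\Sigma]|\ge|d\rho(a)v|\gg L|\Sigma^\circ|$ for large $L$. ∎

## 3. Gaussian observations

Let $Z$ be a bounded random vector in $V$, and let $\xi$ be an independent standard Gaussian vector. We call $Z+\xi$ an *observation* of $Z$, and define
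$$F(Z):=\mathcal I(Z;Z+\xi),\qquad\Sigma=\Sigma(Z):=\mathrm{Cov}(Z\mid Z+\xi),$$
where $\mathcal I$ is mutual information. Let $\mathsf T$ be the symmetric tensor of conditional third central moments of $Z$, with matrix slices $\mathsf T_i$. Up to sign, $\Sigma$ and $\mathsf T$ are also the conditional central moments of $\xi$. Consequently **all moments of $\Sigma$ and $\mathsf T$ are bounded independently of $Z$**.

Write $\mathrm{Ent}$ for Shannon entropy and $\lfloor Z\rfloor$ for the unit grid cube containing $Z$. Both $\mathrm{Ent}(\lfloor Z\rfloor\mid Z+\xi)$ and $\mathcal I(Z;Z+\xi\mid\lfloor Z\rfloor)$ are $O(1)$, so
$$F(Z)=\mathrm{Ent}(\lfloor Z\rfloor)+O(1).\tag{3.1}$$
Thus $F(e^sZ)$ measures entropy at scale $e^{-s}$.

Let $I$ be an interval of length $|I|\ge1$. A subscript $I$, as in $F_I$ or $\mathbb E_I$, means that $Z$ is replaced by $e^sZ$ and the result is averaged over $s\in I$. We write $F(Z\mid W)$ and $\Sigma(Z\mid W)$ for the conditional versions, with $\xi$ independent of $(Z,W)$.

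### 3.1. Convexity

**Lemma 3.1.** *For a symmetric operator $A$ and a polynomial $\varphi$,*
$$\frac d{dr}\Big|_{0}F(e^{rA}Z)=\mathbb E\,\mathrm{tr}(A\Sigma),\tag{3.2}$$
$$\frac d{dr}\Big|_{0}\mathbb E\varphi(\Sigma(e^{rA}Z))=\mathbb E\Big[\varphi'(\Sigma)[A\Sigma+\Sigma A-2\Sigma A\Sigma]+\sum_{i,j}A_{ij}\,\varphi''(\Sigma)[\mathsf T_i,\mathsf T_j]\Big].\tag{3.3}$$

*Proof.* Let $\varrho_r$ be the density of $Z+e^{-rA}\xi$, and put $U_r=\nabla^2\log\varrho_r$. As a function of this variable, the conditional covariance is
$$\Sigma_r=\mathrm{Id}+e^{-rA}U_re^{-rA}.$$
At $r=0$ we also have $\partial_i\Sigma=\mathsf T_i$. Put $\mathcal L=\sum A_{ij}\partial_i\partial_j$. At $r=0$ the heat equation gives
$$\partial_r\varrho=-\mathcal L\varrho,\qquad\partial_r\Sigma=-AU-UA-2UAU-\mathcal L\Sigma-2\langle A\nabla\log\varrho,\nabla\rangle\Sigma.$$
Now differentiate
$$F(e^{rA}Z)=-\int\varrho_r\log\varrho_r+r\,\mathrm{tr}A+\text{const}\qquad\text{and}\qquad\int\varphi(\Sigma_r)\varrho_r,$$
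and integrate by parts. Since $Z$ is bounded, all integrands have Gaussian decay. The first derivative is $\mathbb E\,\mathrm{tr}(AU)+\mathrm{tr}A$. The second is
$$\mathbb E\big[\varphi'(\Sigma)[-AU-UA-2UAU]+\mathcal L(\varphi(\Sigma))-\varphi'(\Sigma)[\mathcal L\Sigma]\big].$$
Substitute $U=\Sigma-\mathrm{Id}$. ∎

Since $F$ is invariant under orthogonal maps, (3.2) gives
$$|F(MZ)-F(Z)|\ll\log\max(\|M\|,\|M^{-1}\|).\tag{3.4}$$

The next lemma is the key observation. After averaging over scales, entropy is almost convex along $r\mapsto e^{rA}$, and a commutator measures its strict convexity.

**Lemma 3.2.** *For symmetric $A\ne0$,*
$$F_I(e^AZ)-F_I(Z)\ge\mathbb E_I\mathrm{tr}(A\Sigma)+c\,|A|^{-3}\big(\mathbb E_I|[A,\Sigma]|^2\big)^2-O\big(1+|A|^2/|I|\big).$$

*Proof.* We may assume $|A|\ge1$. Put $E=A/|A|$, and evaluate $F$ and $\Sigma$ at $e^se^{rE}Z$. Lemma 3.1 gives
$$\partial_r^2F=2\mathbb E\,\mathrm{tr}(E^2\Sigma-E\Sigma E\Sigma),\qquad\partial_s\mathbb E\,\mathrm{tr}(E^2\Sigma)=2\mathbb E\,\mathrm{tr}(E^2\Sigma-E^2\Sigma^2).$$
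Subtracting,
$$\partial_r^2F=\mathbb E|[E,\Sigma]|^2+\partial_s\mathbb E\,\mathrm{tr}(E^2\Sigma).$$
Hence $\partial_r^2F_I=q(r)+O(1/|I|)$, where $q(r):=\mathbb E_I|[E,\Sigma]|^2\ge0$. By (3.3) and the moment bounds, $q$ and $q'$ are $O(1)$. Therefore $\int_0^1q\gg q(0)^2$. Taylor's formula on $[0,|A|]$ finishes the proof. ∎

### 3.2. A zero-one law for the covariance

Let $\chi:=1$ if $\Sigma\ge\frac12\mathrm{Id}$, and $\chi:=0$ otherwise. Put
$$\delta(Z):=\mathbb E|\Sigma-\chi\,\mathrm{Id}|.$$

**Lemma 3.3.** *We have $\delta_I(Z)^2\ll(\mathbb E_I|\Sigma^\circ|^2)^{1/2}+|I|^{-1}$.*

*Proof.* Call the right side $\eta$. Average (3.3) over $s\in I$, with $A=\mathrm{Id}$. The choices $\varphi=|\Sigma^\circ|^2$ and $\varphi=|\Sigma-\mathrm{Id}|^2$ give
$$\mathbb E_I\Big[2\langle\Sigma^\circ,\Sigma-\Sigma^2\rangle+\sum_i|\mathsf T_i^\circ|^2\Big]=O(|I|^{-1}),$$
$$\mathbb E_I\Big[-2\,\mathrm{tr}\big(\Sigma(\mathrm{Id}-\Sigma)^2\big)+\sum_i|\mathsf T_i|^2\Big]=O(|I|^{-1}).$$
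The first identity gives $\mathbb E_I\sum|\mathsf T_i^\circ|^2\ll\eta$.

A symmetric 3-tensor with scalar slices vanishes. Indeed, if $\mathsf T_i=t_i\mathrm{Id}$ and $j\ne i$, then $t_i=\mathsf T_{ijj}=\mathsf T_{jij}=0$. Hence $\sum|\mathsf T_i|^2\ll\sum|\mathsf T_i^\circ|^2$, and the second identity gives $\mathbb E_I\mathrm{tr}(\Sigma(\mathrm{Id}-\Sigma)^2)\ll\eta$.

Finally, let $\sigma\ge0$ be the least eigenvalue of $\Sigma$. Then $|\Sigma-\sigma\mathrm{Id}|\ll|\Sigma^\circ|$ and $(\sigma-\chi)^2\le2\sigma(1-\sigma)^2$. The lemma follows. ∎

We also need to know that a little extra information does not change the covariance at most scales.

**Lemma 3.4.** *Let $\Sigma=\Sigma(Z\mid W)$ and $\Sigma'=\Sigma(Z\mid W,W')$, defined with the same noise. Then*
$$\mathbb E_I|\Sigma-\Sigma'|^2\ll\big(\mathcal I(Z;W'\mid W)/|I|\big)^{1/2}+|I|^{-1}.$$

*Proof.* Let $R=\Sigma-\mathbb E[\Sigma'\mid W,Z+\xi]$. The law of total variance gives $0\le R\le\Sigma$. For every $s$,
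$$0\le F(e^sZ\mid W)-F(e^sZ\mid W,W')=\mathcal I(e^sZ+\xi;W'\mid W)\le\mathcal I(Z;W'\mid W).$$
So (3.2) gives $\mathbb E_I\mathrm{tr}R\le\mathcal I(Z;W'\mid W)/|I|$.

By (3.3) with $A=\mathrm{Id}$ and $\varphi=\mathrm{tr}$, we have $\mathbb E_I\mathrm{tr}(\Sigma-\Sigma^2)=O(|I|^{-1})$, and likewise for $\Sigma'$. Therefore
$$\mathbb E_I|\Sigma-\Sigma'|^2=\mathbb E_I\mathrm{tr}(\Sigma'^2-\Sigma^2+2\Sigma R)\le2\mathbb E_I\mathrm{tr}(\Sigma R)+O(|I|^{-1}).$$
Use $\mathrm{tr}(\Sigma R)\le(\mathrm{tr}\Sigma)^{3/2}(\mathrm{tr}R)^{1/2}$ and Cauchy–Schwarz. ∎

### 3.3. Comparing distant scales

Lemma 3.3 still allows a measure to alternate between looking atomic and looking uniform. To exclude this, we couple all scales. Let $\mathcal B$ be a Brownian motion in $V$ independent of $Z$. Then
$$O_s:=e^sZ+e^{-s}\mathcal B_{e^{2s}}$$
is an observation of $e^sZ$. Let $\Sigma_s$ and $\chi_s$ be the associated variables. For $r\ge0$, put
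$$v_I(r):=\frac1{|I|}\int_{\{s:\ s,\,s-r\in I\}}\mathbb P(\chi_s=1,\ \chi_{s-r}=0)\,ds.$$
Clearly $v_I\le1$ and $v_I(r+r')\le v_I(r)+v_I(r')$.

**Lemma 3.5.** *If $M\in\mathrm{SL}(V)$ and $e^{r-R}\le\|M\|\|M^{-1}\|\le e^r$, then*
$$v_I(r)\ll\delta_I(MZ)+e^{2R}\delta_I(Z).$$

*Proof.* Let $O$ be an observation of $Z$, and let $0<\|N\|\le1$. With a fresh Gaussian $\xi'$, the vector $O'=NO+(\mathrm{Id}-NN^{\mathsf T})^{1/2}\xi'$ is an observation of $NZ$. Let $\Sigma',\chi'$ be its associated variables. The law of total variance gives $\mathbb E[N\Sigma N^{\mathsf T}\mid O']\le\Sigma'$. When $\chi=1$ we have $\mathrm{tr}(N\Sigma N^{\mathsf T})\ge\|N\|^2/2$. Thus
$$\mathbb P(\chi=1,\chi'=0)\le2\|N\|^{-2}\,\mathbb E[\mathrm{tr}\Sigma';\,\chi'=0]\ll\|N\|^{-2}\delta(NZ).$$

Starting from $O_s$, apply this construction first with $N_1=M/\|M\|$ and then with $N_2=e^{-r}N_1^{-1}$. Note that $e^{-R}\le\|N_2\|\le1$. The result is $e^{-r}O_s$ plus an independent Gaussian of covariance $(1-e^{-2r})\mathrm{Id}$. Its joint law with $(Z,O_s)$ is therefore that of $O_{s-r}$, and
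$$\mathbb P(\chi_s=1,\chi_{s-r}=0)\ll\delta(e^{s-\log\|M\|}MZ)+e^{2R}\delta(e^{s-r}Z).$$
Since $0\le\log\|M\|\le r$, integrating in $s$ proves the lemma. ∎

**Lemma 3.6.** *Fix $0<a_0<a_1<a_2$. For large $n$, put*
$$J=[a_0n,a_1n],\qquad I=[a_0n,a_2n].$$
*Suppose that $|Z|\le1$, and that $Z$ lies in any given ball of radius $e^{-a_2n}$ with probability at most $e^{-(Da_1+2)n}$. Then*
$$F_J(Z)\ge\frac D2|J|-O\Big(1+n\,\delta_I(Z)+\int_0^{|I|}v_I(r)\,dr\Big).$$

*Proof.* Let $s\in J$. We have $|O_s|\le e^s+n$ with probability $1-O(e^{-n})$. Hence, with probability $1-O(e^{-n/2})$, the density of $O_s$ at the observed point is at least $e^{-Ds-n}$. For such observations, Bayes' formula shows that the conditional law of $Z$ gives mass at most $e^{-n}$ to every ball of radius $e^{-a_2n}$.

Given $O_s$, observing $O_{s'}$ with $s'>s$ amounts to observing $(e^{2s'}-e^{2s})^{1/2}Z$ with fresh noise. So, for the same observations, (3.2) and (3.1) give
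$$\int_s^{a_2n}\mathbb E[\mathrm{tr}\Sigma_{s'}\mid O_s]\,ds'\ge n-O(1).$$
Integrate over the event $\chi_s=0$, which is determined by $O_s$. We obtain
$$\mathbb P(\chi_s=0)\ll e^{-n/2}+\frac1n\int_s^{a_2n}\big(\delta(e^{s'}Z)+\mathbb P(\chi_{s'}=1,\chi_s=0)\big)\,ds'.$$
Thus $\int_J\mathbb P(\chi_s=0)\,ds$ is bounded by the error term in the statement. To conclude, use $F\ge0$ and integrate the inequality
$$\partial_sF(e^sZ)=\mathbb E\,\mathrm{tr}\Sigma_s\ge D-O\big(\mathbb P(\chi_s=0)+\delta(e^sZ)\big).\qquad∎$$

## 4. The entropy argument

To show that a bad event has exponentially small probability, we will condition on it. We must therefore allow walks whose law has small relative entropy with respect to $\mu^{\otimes n}$. We repeatedly use the entropy inequality
$$\int\psi\,dP'\le\mathrm{KL}(P'\|P)+\log\int e^\psi dP.\tag{4.1}$$

### 4.1. The linear statement

An *$\eta$-perturbed walk of length $n$* consists of a random variable $W$, a frame $u$ determined by $W$, a random vector $Z\in V$, and a random sequence $\mathbf g=(g_1,\dots,g_n)$, subject to two conditions:

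- $\mathbb E\,\mathrm{KL}\big(\mathrm{law}(\mathbf g\mid W,Z)\,\|\,\mu^{\otimes n}\big)\le\eta n$;
- the vectors $Z_t:=\mathrm{Ad}(b(g_t\cdots g_1,u))Z$ satisfy $|Z_t|\le e^{-n}$ for $0\le t\le n$.

Put $\Phi_t^I:=F_I(Z_t\mid W,\mathbf g)$.

**Proposition 4.1.** *Fix $0<a_0<a_1<a_2$ and $\varepsilon>0$, and let $I,J$ be as in Lemma 3.6. There is $\eta>0$ such that every $\eta$-perturbed walk of length $n\ge1/\eta$ satisfies the following.*

*(a) $\Phi_n^J\ge\Phi_0^J-\varepsilon n$.*

*(b) Suppose that $\Phi_n^I\le\Phi_0^I+\eta n$. Suppose also that, with probability at least $1-\eta$, the conditional laws of all the $Z_t$ given $(W,\mathbf g)$ give mass at most $e^{-(Da_1+3)n}$ to every ball of radius $e^{-a_2n}$. Then $\Phi_n^J\ge D|J|/2-\varepsilon n$.*

*Proof.* Consider any sequence of perturbed walks with $\eta\to0$ and $n\to\infty$. It suffices to prove both conclusions with $o(n)$ in place of $\varepsilon n$.

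**Step 1: entropy increases unless the covariance is scalar.** Fix a large $L$. Let $E_t$ be the expected relative entropy of the law of $(g_{t+1},\dots,g_{t+L})$ given $(W,Z,g_1,\dots,g_t)$, with respect to $\mu^{\otimes L}$. The chain rule gives $\sum_tE_t\le L\eta n$.

Put $u_t=(g_t\cdots g_1)\cdot u$, $h_t=h_L(u_t)$ and $\tilde Z_t=\mathrm{Ad}(h_t)^{-1}Z_t$. Let $A_t$ be the operator of Lemma 2.4 for the frame $u_t$ and the next $L$ increments. Then $Z_{t+L}$ is an orthogonal image of $e^{A_t}\tilde Z_t$. By (4.1) and Lemma 2.4(b), we have $\mathbb E|A_t-A_t^\flat|\ll1+E_t$.

Write
$$\Sigma^{(t)}=\Sigma(\tilde Z_t\mid W,\mathbf g),\qquad\beta_t=\mathbb E_I|(\Sigma^{(t)})^\circ|^2.$$
Apply (3.4) and Lemma 3.2 conditionally on $(W,\mathbf g)$, and then Jensen's inequality. This gives
$$\Phi^I_{t+L}-\Phi^I_t\ge\mathbb E_I\mathrm{tr}(A_t^\flat\Sigma^{(t)})+cL^{-3}\big(\mathbb E_I|[A_t^\flat,\Sigma^{(t)}]|^2\big)^2-O(1+E_t+L^2/n).$$

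We make two replacements on the right. First, replace $\Sigma^{(t)}$ by $\Sigma(\tilde Z_t\mid W,g_1,\dots,g_t)$. Since $\mathcal I(Z;\mathbf g\mid W)\le\eta n$, Lemma 3.4 shows that the two differ by $o(1)$ in mean square, uniformly in $t$. The new covariance depends only on $W,Z,g_1,\dots,g_t$, the scale and the noise.

Second, replace the next $L$ increments by an independent sample from $\mu^{\otimes L}$. By Pinsker's inequality, the two samples can be coupled to agree outside an event of probability at most $E_t^{1/2}$. By Cauchy–Schwarz, the cost is $O_L(E_t^{1/4})$.

After these replacements, Lemma 2.4(a),(b) shows that the linear term is $O(1)$, and Lemma 2.4(c) bounds the commutator from below. Thus
$$\Phi^I_{t+L}-\Phi^I_t\ge cL\beta_t^2-O(1)-O_L(E_t+E_t^{1/4})-o_L(1),$$
where $c$ and the $O(1)$ do not depend on $L$. By (3.4) and (4.1), we also have $|\Phi^I_{t+1}-\Phi^I_t|\ll1+\eta n$. Sum over $t_0\le t\le n-L$ and divide by $L$. Uniformly for $t_0\le n/2$,
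$$\Phi_n^I-\Phi_{t_0}^I\ge c\sum_{t=t_0}^n\beta_t^2-O(n/L)-o_L(n).$$
The same argument applies to $J$. Letting $L$ tend to infinity sufficiently slowly along the sequence, we obtain
$$\Phi_n^I-\Phi_0^I\ge c\sum_{t=0}^n\beta_t^2-o(n),\qquad\Phi_n^J\ge\Phi_{t_0}^J-o(n)\quad(t_0\le n/2).\tag{4.2}$$
This proves (a).

**Step 2: uniformity spreads to coarser scales.** Assume the hypotheses of (b). Let $\delta_t$ be the expectation of $\delta_I(\tilde Z_t)$, computed for the conditional law given $(W,\mathbf g)$. By (4.2) and Lemma 3.3, $\sum_t\delta_t=o(n)$. Choose $t_0\le n/2$ with $\delta_{t_0}=o(1)$. Let $v_I$ be the function of §3.3 for the conditional law of $\tilde Z_{t_0}$.

For $t\ge t_0$ we have $\tilde Z_t=M_t\tilde Z_{t_0}$, where
$$M_t=\mathrm{Ad}\big(h_t^{-1}\,b(g_t\cdots g_{t_0+1},u_{t_0})\,h_{t_0}\big).$$
Put $r_t=\log(\|M_t\|\|M_t^{-1}\|)$. Then $r_{t_0}=0$ and
$$|r_{t+1}-r_t|\le\ell_t:=C(1+\log\|g_{t+1}\|),$$
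with $C$ independent of $L$. By Lemma 2.3(b) and (4.1), we have $r_n\ge cn$ with probability $1-o(1)$. The moment assumption and (4.1) also give
$$\mathbb E\sum_t\ell_t\mathbf 1_{\ell_t>R}\le\epsilon(R)n+o(n),\qquad\text{where }\epsilon(R)\to0\text{ as }R\to\infty.$$

Every $r\in[0,r_n)$ belongs to some interval $[r_t,r_{t+1})$. On this interval use Lemma 3.5 with $M=M_t$ if $\ell_t\le R$, and use $v_I\le1$ otherwise. Taking expectations,
$$\mathbb E\int_0^{cn}v_I(r)\,dr\ll R\sum_t(\delta_t+e^{2R}\delta_{t_0})+\epsilon(R)n+o(n).$$
Letting $n\to\infty$ and then $R\to\infty$ shows that the left side is $o(n)$. Since $v_I(jr)\le jv_I(r)$, we also have $\mathbb E\int_0^{|I|}v_I=o(n)$.

The elements $h_t$ are bounded, so with probability $1-o(1)$ Lemma 3.6 applies to the conditional law of $\tilde Z_{t_0}$. Together with (3.4), it gives $\Phi_{t_0}^J\ge D|J|/2-o(n)$. Now (4.2) proves (b). ∎

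### 4.2. From positive dimension to almost full dimension

We write $\mathrm B(y,r)$ for the ball of radius $r$ in $Y$.

**Proposition 4.2.** *Given $\kappa,\varepsilon\in(0,1)$, there are $a_1,a'>2$, an integer $K$ and $c>0$ such that the following holds for all large $n$, all frames $u$ and all probability measures $\theta$ on $Y$.*

*Let $y$ have law $\theta$ and be independent of the walk. Put $y_t=B_ty$ and $\theta_t=(B_t)_*\theta$. Then the probability that both of the following hold is at most $e^{-cn}$:*

*(i) for $0\le j\le K$, we have $y_{jn}\in Y(n)$ and $\theta_{jn}(\mathrm B(y_{jn},e^{-a'n}))\le e^{-\kappa a'n}$;*

*(ii) $\theta_{Kn}(\mathrm B(y_{Kn},e^{-a_1n}))\ge e^{-(D-\varepsilon)a_1n}$.*

*Proof.* Choose $q\ge1$ such that
$$\prod_{t=1}^n\sup_u\|\mathrm{Ad}\,b(g_t,u)^{\pm1}\|\le e^{qn}\tag{4.3}$$
with probability at least $1-e^{-n}$. Choose constants in the following order:
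$$a_0=2q+2,\qquad\varepsilon^2a_1>2D(Da_0+4),\qquad\kappa a'\ge D(a_1+q+2)+5,\qquad a_2=a'+q+1.$$
Let $\eta_0$ be given by Proposition 4.1 with error parameter $1$, and take $K>2Da_2/\eta_0$. Let $\eta\le\min(\eta_0,1)$ be given by that proposition with error parameter $1/K$.

Split time into $K$ blocks of length $n$. Let $\mathcal E$ be the event that (i) and (ii) hold and that (4.3) holds in each block. It suffices to contradict $\mathbb P(\mathcal E)\ge e^{-\eta n}$. Assume this inequality, and work with the law conditioned on $\mathcal E$. Its relative entropy with respect to the original law is at most $\eta n$.

For $s\ge2n$, let $\mathcal P_s$ be the Voronoi partition of $Y(n)$ given by a maximal $e^{-s}$-separated set. It has $O(e^{Ds})$ cells, and a set of diameter $O(e^{-s})$ meets $O(1)$ of them. Write $\mathbf g^*=(g_1,\dots,g_{Kn})$ and
$$\Psi_j(s):=\mathrm{Ent}(\mathcal P_s(y_{jn})\mid\mathbf g^*),\qquad\text{so that}\quad0\le\Psi_j(s)\le Ds+O(1).$$

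*Linearising a block.* Fix $j<K$. Let $\Pi$ be the cell of $\mathcal P_{(q+2)n}$ containing $y_{jn}$, with centre $y_\Pi$. Write $y_{jn}=\exp(Z)y_\Pi$ with $|Z|\ll e^{-(q+2)n}$. Let $\mathbf g$ be the increments from time $jn$ to $(j+1)n$, and let $W$ consist of $\Pi$ and all other increments.

Under the original law, $\mathbf g$ is independent of $y$ and the other increments, and these determine $(W,Z)$. So the chain rule gives the relative entropy bound of §4.1. Also $|Z_t|\ll e^{-2n}$ by (4.3). With the frame $\gamma_{jn}\cdot u$, we thus have an $\eta$-perturbed walk.

For $b\in S$ there is the exact identity $b\exp(Z)y_\Pi=\exp(\mathrm{Ad}(b)Z)\,by_\Pi$. At both ends of the block these exponential charts are uniformly bi-Lipschitz, by (i). Let $s\ge a_0n$. By (4.3), given $\mathbf g^*$, each of $\mathcal P_s(y_{jn})$ and $\mathcal P_s(y_{(j+1)n})$ determines $\Pi$ up to $O(1)$ choices. Hence (3.1) gives
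$$\begin{aligned}\Psi_j(s)&=\mathrm{Ent}(\Pi\mid\mathbf g^*)+F(e^sZ_0\mid W,\mathbf g)+O(1),\\ \Psi_{j+1}(s)&=\mathrm{Ent}(\Pi\mid\mathbf g^*)+F(e^sZ_n\mid W,\mathbf g)+O(1).\end{aligned}\tag{4.4}$$

*Non-concentration.* Given $(\Pi,\mathbf g^*)$, the law of $y_{jn}$ is the normalised restriction of $\theta_{jn}$ to the part of $\Pi$ compatible with $\mathcal E$. The probability that the normalising mass is less than $e^{-D(q+2)n-2n}$ is
$$\ll e^{-2n}/\mathbb P(\mathcal E)\le e^{-n}.$$
A ball of radius $e^{-a_2n}$ for $Z_t$ corresponds to a set of diameter less than $e^{-a'n}$ for $y_{jn}$. By (i), outside the exceptional event its conditional mass is at most
$$e^{(-\kappa a'+D(q+2)+2)n}\le e^{-(Da_1+3)n}.$$

*Conclusion.* By the choice of $K$, the average of $\Psi_{j+1}-\Psi_j$ over $I$ is at most $\eta_0n/2+O(1)$ for some $j$. By (4.4), Proposition 4.1(b) applies to that block. Applying Proposition 4.1(a) to each later block gives
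$$\frac1{|J|}\int_J\Psi_K(s)\,ds\ge\frac D2(a_1-a_0)n-3n.$$
On the other hand, given $\mathbf g^*$, the points satisfying (ii) are covered by at most $e^{(D-\varepsilon)a_1n}$ balls of radius $2e^{-a_1n}$. So $\Psi_K(s)\le\min(Ds,(D-\varepsilon)a_1n)+O(1)$ on $J$, and
$$\frac1{|J|}\int_J\Psi_K(s)\,ds\le\frac D2(a_1+a_0)n-\frac{\varepsilon^2a_1n}{2D}+O(1).$$
The two bounds contradict the choice of $a_1$. ∎

## 5. Non-escape of mass

We adapt the height functions of Eskin–Margulis [EM] and Benoist–Quint [BQ1] to the cocycle.

**Proposition 5.1.** *For all $x$ and $n$, we have $\mathbb E\,\mathrm{ht}(\gamma_nx)^\kappa\ll1+e^{-cn}\mathrm{ht}(x)$.*

*Proof.* Represent $x$ by a lattice $\Lambda$ of covolume one. For a primitive subgroup $\Lambda'$ of rank $0<i<k$ and covolume $|\Lambda'|$, put $\phi(\Lambda')=|\Lambda'|^{-1/(i(k-i))}$. Let $\alpha(x)=\max(1,\max\phi)$. Minkowski's theorem gives $\mathrm{ht}^{1/(k-1)}\le\alpha\ll\mathrm{ht}$.

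Fix a small $\kappa$. By (2.1), we can fix $L$ so that $L$ steps of the walk multiply each $\phi(\Lambda')^\kappa$ by at most $1/(4k)$ on average. These steps multiply every $\phi(\Lambda')$ by at most $\|\gamma_L\|^{O(1)}$. So, for a large constant $R$, the subgroups with $\phi\le\alpha(x)/R$ together contribute at most $\alpha(x)^\kappa/4$ to $\mathbb E\alpha(\gamma_Lx)^\kappa$.

Suppose that two distinct primitive subgroups $\Lambda',\Lambda''$ of rank $i$ both have $\phi>\alpha(x)/R$. Their intersection has rank $i-j$ with $j\ge1$. The inequality $|\Lambda'\cap\Lambda''||\Lambda'+\Lambda''|\le|\Lambda'||\Lambda''|$ then gives $\alpha(x)^{2j^2}\le R^{2i(k-i)}$. Hence, when $\alpha(x)$ is large, there is at most one such subgroup of each rank. It follows that for all $x$,
$$\mathbb E\alpha(\gamma_Lx)^\kappa\le\tfrac12\alpha(x)^\kappa+O(1).$$
Iterate this inequality, use the moment assumption for the remaining fewer than $L$ steps, and decrease $\kappa$. ∎

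## 6. The diagonal is unstable

We measure the separation of two lattices by an algebraic quantity that expands in both cases.

In Case I, regard the vectors of $\mathbb R^d$ as linear forms in $d$ variables. In Case II, identify $v$ with the binary form $v_1\mathsf x^2+\sqrt2v_2\mathsf{xy}+v_3\mathsf y^2$, whose discriminant is $-2Q(v)$. (This polynomial model is also used in [BKL.]) Then $p\in\mathcal C$ exactly when the forms in $p$ have a common factor.

Multiplication of forms is an $H$-equivariant bilinear map into an irreducible representation $\mathcal W$. Here $\mathcal W=\mathrm{Sym}^2\mathbb R^d$ in Case I, and $\mathcal W$ is the space of binary quartics in Case II. Testing on squares shows that $\|g\|_{\mathcal W}\gg\|g\|^2$.

For a $k$-plane $p$ and a linear map $T:p\to\mathbb R^d$, define
$$\mathcal N(T):=\max_{v,w\in p\text{ orthonormal}}\|v\cdot Tw-w\cdot Tv\|.$$
For injective $T$, put $\omega(T):=\mathcal N(T)/\|\wedge^kT\|^{1/k}$. This is unchanged when $T$ is rescaled.

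**Lemma 6.1.** *Suppose $\|\wedge^kT\|=1$. Then:*

*(a) $\|T\|\ll1+\omega(T)$;*

*(b) $\omega(T)\gg\Delta(p)^{O(1)}d(p,Tp)$;*

*(c) $\omega(gTg^{-1})\gg\|g\|^{-O(1)}\omega(T)$ for $g\in H$;*

*(d) if $\omega(T)>0$, then $\mathbb P\big(\omega(\gamma_nT\gamma_n^{-1})\le r\,\omega(T)\big)\ll r^\kappa e^{-cn}$ for all $r>0$.*

*Proof.* If a linear map $T'$ has $\mathcal N(T')=0$, then the rational function $T'v/v$ does not depend on $v\in p\smallsetminus\{0\}$. So $T'$ is zero or injective. By compactness and homogeneity, $\|T'\|\ll\mathcal N(T')+\|\wedge^kT'\|^{1/k}$ for all $p$ and $T'$. This proves (a).

If $\Delta(p)>0$, then $p$ contains two coprime forms, so this rational function is constant. The kernel of the seminorm $\mathcal N$ is then $\mathbb R\iota$, where $\iota$ is the inclusion of $p$. Hence the continuous semialgebraic function
$$p\mapsto\min\{\mathcal N(T'):\mathrm{dist}(T',\mathbb R\iota)=1\}$$
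can vanish only where $\Delta$ does. By the Łojasiewicz inequality it is $\gg\Delta(p)^{O(1)}$. Our normalisation gives $\mathrm{dist}(T,\mathbb R\iota)\gg d(p,Tp)$, and (b) follows.

Finally, assume $\omega(T)>0$. Let $v,w$ realise $\mathcal N(T)$, and let $\zeta\in\mathcal W$ be the unit vector in the direction of $v\cdot Tw-w\cdot Tv$. Testing $gTg^{-1}$ on the pair $gv,gw$ gives
$$\frac{\omega(T)}{\omega(gTg^{-1})}\ll\frac{\|g\|_{\mathcal W}}{\|g\zeta\|}\cdot\frac{s_2(g)}{s_1(g)}\cdot\Big(\frac{\|\wedge^kg\|}{\|gw_p\|}\Big)^{1/k}.$$
This implies (c). For $g=\gamma_n$, a small moment of the right side is $O(e^{-cn})$, by Lemma 2.2, (R1) and Hölder's inequality. This proves (d). ∎

**Proposition 6.2.** *If $\Delta(x)>0$ and $\pi(x)\ne\pi(x')$, then for all $n$ and $r>0$,*
$$\mathbb P\big(d_X(\gamma_nx,\gamma_nx')\le r\big)\ll r^\kappa\Big(1+e^{-cn}\frac{\mathrm{ht}(x)\,\mathrm{ht}(x')}{\Delta(x)\,d(\pi(x),\pi(x'))}\Big).$$

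*Proof.* We may assume that $r$ is small. Let $\Lambda_j,\Lambda'_j$ be the representatives of covolume one of $x_j=\gamma_jx$ and $x_j'=\gamma_jx'$. Let $\mathcal T_j$ be the set of linear maps between their spans that carry $\Lambda_j$ onto $\Lambda'_j$. Conjugation and rescaling give bijections $T\mapsto T_j$ from $\mathcal T_0$ to $\mathcal T_j$.

The number of elements of $\mathcal T_j$ with $\omega\le1$ is $\ll(\mathrm{ht}(x_j)\mathrm{ht}(x'_j))^{O(1)}$. Indeed, these maps have bounded norm by Lemma 6.1(a), and they are determined by their values on a reduced basis of $\Lambda_j$.

If $d_X(x_n,x_n')\le r$, then some $T$ has $\omega(T_n)\ll r$. Let $j$ be minimal such that $\omega(T_i)\le1$ for all $j\le i\le n$. By Lemma 6.1(b),(c), we have $\omega(T_j)\gg\sigma_j$, where
$$\sigma_0=\Delta(x)^{O(1)}d(\pi(x),\pi(x')),\qquad\sigma_j=\|g_j\|^{-O(1)}\quad(j\ge1).$$
Condition on $g_1,\dots,g_j$. By Lemma 6.1(d), the probability that such a $T$ exists with this value of $j$ is
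$$\ll\min\Big(1,\ (\mathrm{ht}(x_j)\mathrm{ht}(x'_j))^{O(1)}(r/\sigma_j)^\kappa e^{-c(n-j)}\Big).$$
Use $\min(1,t)\le t^\tau$ with $\tau$ small. The term $j=0$ then has the required form. For $j\ge1$, Hölder's inequality and Proposition 5.1 bound the expectation by a constant times
$$r^{\tau\kappa}e^{-c(n-j)}\big(1+e^{-cj}\mathrm{ht}(x)\mathrm{ht}(x')\big).$$
Sum over $j$. ∎

## 7. Proof of Theorem 2.1

Let $\mathsf Pf(x):=\int f(gx)\,d\mu(g)$, and assume $\|f\|_{\rm Lip}\le1$. The moment assumption gives $C_2,\kappa_2>0$ such that, for $m\ge1$,
$$|\mathsf P^mf(x)-\mathsf P^mf(x')|\le\mathbb E\min\big(2,\|\gamma_m\|^dd_X(x,x')\big)\le e^{C_2m}d_X(x,x')^{\kappa_2}.\tag{7.1}$$

The function $\bar f(p):=m_p(f)$ is Lipschitz, by §2.2. Integrating Lemma 2.3(c) over $p'$ with respect to $\bar\nu$ gives
$$\|\mathsf P^m(\bar f\circ\pi)-\nu(f)\|_\infty\ll e^{-cm}.\tag{7.2}$$

### 7.1. Mixing in the fibres

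We use exponential mixing on $Y$ in the following form; see [KM, §2.4 and Appendix]. There is $\tau>0$ such that, for bounded Lipschitz functions $f_1,f_2$ of mean zero and $b\in S$,
$$\Big|\int_Yf_1(by)f_2(y)\,dy\Big|\ll\|b\|^{-\tau}\|f_1\|_{\rm Lip}\|f_2\|_{\rm Lip}.$$

**Lemma 7.1.** *There are $c_2,\sigma,\varepsilon\in(0,1)$ such that the following hold whenever $\bar f=0$.*

*(a) $\|\mathsf P^mf\|_{L^2(m_p)}\ll e^{-c_2m}$ for every $p$ and $m$.*

*(b) Let $r$ be small and $m=\lfloor\sigma\log(1/r)\rfloor$. Let $\theta'$ be a measure on $Y$ of mass at most one, carried by points $y$ of injectivity radius at least $r$ with $\theta'(\mathrm B(y,r))\le r^{D-\varepsilon}$. Then for every frame $u$,*
$$\Big|\int\mathsf P^mf([uy])\,d\theta'(y)\Big|\ll r^c.$$

*Proof.* Let $B,B'$ be independent copies of $B_m$, for a frame of $p$. Expanding the square and using mixing gives
$$\|\mathsf P^mf\|^2_{L^2(m_p)}\ll\mathbb E\|B'B^{-1}\|^{-\tau}.$$
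We may decrease $\tau$. Given $B$, choose a unit vector $w$ with $\|Bw\|\le1$. Then $\|B'B^{-1}\|\ge\|B'w\|$, so (a) follows from (2.1).

For (b), convolve $\theta'$ with normalised Haar measure on the ball of radius $r/2$ in $S$. By (7.1), the integral changes by $O(e^{C_2m}r^{\kappa_2})$. The new measure has density $O(r^{-\varepsilon})$, and hence $L^2$-norm $O(r^{-\varepsilon/2})$. By (a), its integral is $O(r^{-\varepsilon/2}e^{-c_2m})$. Take $\sigma\le\kappa_2/(2C_2)$ and $\varepsilon=c_2\sigma$. ∎

### 7.2. Proof of Theorem 2.1(a)

By (7.2), we may assume $\bar f=0$. Fix $\kappa<1$ as in Proposition 6.2, and $\sigma,\varepsilon$ as in Lemma 7.1. Let $a_1,a',K$ be given by Proposition 4.2 for the pair $(\kappa/2,\varepsilon)$.

Choose a large integer $R_0$, and then a much larger integer $R_1$. Every large $N$ can be written as
$$N=n_0+n_1+Kn+m,$$
where $n\asymp N$, $R_0n\le n_0\le2R_0n$, $n_1=R_1n$ and $m=\lfloor\sigma a_1n\rfloor$. We may assume $\mathrm{ht}(x)/\Delta(x)\le e^n$, since otherwise the claim is trivial for small $c$.

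**Separating the planes.** Let $z,z'$ be independent with law $\mu^{*n_0}*\delta_x$. With probability $1-O(e^{-cn_0})$,
$$\frac{\mathrm{ht}(z)\,\mathrm{ht}(z')}{\Delta(z)\,d(\pi(z),\pi(z'))}\le e^{O(n_0)}.\tag{7.3}$$
This follows from Proposition 5.1, Lemma 2.3(c) and the moment assumption, because $\Delta(gx)\gg\|g\|^{-O(1)}\Delta(x)$ for $g\in H$. The constants here do not depend on $R_0$ or $R_1$.

**Moving to a single fibre.** Take $\gamma$ with law $\mu^{*n_1}$ and a walk $(\gamma_t)$, independent of each other and of $z,z'$. Put $z_t=\gamma_t\gamma z$ and $z'_t=\gamma_t\gamma z'$. Fix a frame $u_*$, and let $u=\gamma\cdot u_*$. By rotating planes, choose measurably $y=y(\gamma,z)\in Y$ with
$$d_X([uy],\gamma z)\ll d(u\mathbb R^k,\gamma\pi(z)).$$
Put $y'=y(\gamma,z')$. Given $\gamma$, the points $y,y'$ are independent with a common law $\theta$. Define $y_t,y'_t,\theta_t$ as in Proposition 4.2.

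If $R_1$ is large, Lemma 2.3(c) and the moment assumption show that, with probability $1-O(e^{-n_0})$,
$$d_X(\gamma_t[uy],z_t)\le e^{-n_0}\quad\text{and}\quad d_X(\gamma_t[uy'],z'_t)\le e^{-n_0}\qquad(t\le Kn+m).\tag{7.4}$$

**Positive dimension.** Let $t\le Kn$. By (7.4) and Proposition 5.1, we have $\mathbb P(y_t\notin Y(n))\ll e^{-cn}$. Put $r'=e^{-a'n}$, and take $R_0\ge a'$. Apply Proposition 6.2 to $z,z'$ for $n_1+t$ steps. For large $R_1$, the factor $e^{-cn_1}$ absorbs (7.3). Using (7.4), we obtain
$$\mathbb E\,\theta_t(\mathrm B(y_t,r'))\le\mathbb P\big(d_Y(y_t,y'_t)\le r'\big)\ll r'^\kappa+e^{-cn_0}.$$
For large $R_0$ this is $O(r'^\kappa)$. By Markov's inequality, condition (i) of Proposition 4.2, with exponent $\kappa/2$, holds with probability $1-O(e^{-cn})$.

**Conclusion.** Apply Proposition 4.2 conditionally on $\gamma$. With probability $1-O(e^{-cn})$, condition (i) holds and condition (ii) fails. Let $\theta'$ be the restriction of $\theta_{Kn}$ to the points of $Y(n)$ at which (ii) fails. The omitted mass has expectation $O(e^{-cn})$, and Lemma 7.1(b) applies to $\theta'$ with $r=e^{-a_1n}$. Therefore
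$$|\mathbb Ef(\gamma_{Kn+m}[uy])|\ll e^{-cn}.$$
By (7.4), the same bound holds for $\mathbb Ef(z_{Kn+m})$. Since $z_{Kn+m}$ has law $\mu^{*N}*\delta_x$ and $n\asymp N$, the proof is complete. ∎

### 7.3. Proof of Theorem 2.1(b)

We may assume $\nu(f)=0$. Put $\psi_m=|\mathsf P^mf|$. By (7.2) and Lemma 7.1(a), we have $\nu(\psi_m)\ll e^{-cm}$. By (7.1), $\psi_m$ is uniformly within $e^{-m}$ of a function of Lipschitz norm $e^{O(m)}$. Part (a) therefore gives, for $1\le m\le j-i$,
$$|\mathbb Ef(\gamma_ix)f(\gamma_jx)|\le\mathbb E\psi_m(\gamma_{j-m}x)\ll_xe^{-cm}+e^{O(m)-cj}.$$
Taking $m$ to be a small fixed proportion of $j-i$ bounds the correlation by $O_x(e^{-c(j-i)})$. Hence, for all $N_1<N_2$,
$$\mathbb E\Big(\sum_{N_1<j\le N_2}f(\gamma_jx)\Big)^2\ll_xN_2-N_1.$$
By the Gál–Koksma lemma [GK], such a bound implies that the partial sums are almost surely $o(N^{1/2}(\log N)^{3/2+\epsilon})$ for every $\epsilon>0$. ∎
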